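# A quasipolynomial inverse theorem for directional Gowers norms in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milićević proved an inverse theorem for the norm $U(G_1,\dots,G_k,G,\dots,G)$ on an $\mathbb F_p$-vector space $G=G_1\oplus\dots\oplus G_k$, in high characteristic and with iterated exponential bounds. We remove the assumption on the characteristic and obtain quasipolynomial bounds. The case $k=1$ is a quasipolynomial form of the Tao–Ziegler inverse theorem for all Gowers norms and all primes. We also determine exactly when Tidor's conjecture on approximately symmetric forms holds.

## 1. Introduction

Write $\partial_hf(x)=f(x+h)\overline{f(x)}$ and $\Delta_hP(x)=P(x+h)-P(x)$. If $h$ is a tuple, these symbols denote iterated derivatives. For subgroups $H_1,\dots,H_d$ of a finite abelian group $G$, put
$$\|f\|_{U(H_1,\dots,H_d)}^{2^d}=\mathbb E_{x\in G,\ h_i\in H_i}\,\partial_hf(x).$$
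In a list of subgroups, $H^r$ means $r$ copies of $H$. *Bounded* means of modulus at most 1. Put $\mathrm e(t)=\exp(2\pi it)$ and $\omega=\mathrm e(1/p)$.

A *polynomial of degree at most $d$* is a map $P:G\to\mathbb R/\mathbb Z$ killed by any $d+1$ differences. It is *classical* if its values lie in $\frac1p\mathbb Z/\mathbb Z$.

### Previous results

Milićević [1] proved the inverse theorem for $U(G_1,\dots,G_k,G^r)$ when $p>r$, with an iterated exponential bound. For $k=1$ this is the Gowers norm $U^{r+1}$, for which more is known.

* The qualitative inverse theorem holds in every characteristic, by Bergelson, Tao and Ziegler [10, 11].
* For $p>r$, Gowers and Milićević [7] obtained iterated exponential bounds. Milićević [2] recently made these quasipolynomial.
* For every prime, polynomial bounds are known for $U^3$ (Gowers, Green, Manners and Tao [13]) and for $U^4$ (Green and Peluse [12], after Tidor [9] and Milićević [18]).
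* For higher norms in low characteristic, the only bounds I know of are Milićević's iterated exponential bounds for $U^5$ and $U^6$ over $\mathbb F_2$ [3].

### New results

**Theorem 1.** *Let $p$ be any prime, let $k,r\ge1$, and let $G=G_1\oplus\dots\oplus G_k$ be a finite vector space over $\mathbb F_p$. Suppose that $f$ is bounded and $\|f\|_{U(G_1,\dots,G_k,G^r)}\ge c>0$. Then there are a polynomial $P$ of degree at most $k+r-1$ and bounded functions $g_i$, with $g_i$ independent of the $G_i$-coordinate, such that*
$$\Big|\mathbb E_x f(x)\,\mathrm e(-P(x))\prod_{i=1}^kg_i(x)\Big|\ge\exp\Big(-\big(2+\log(1/c)\big)^{C}\Big),\qquad C=C(p,k,r).$$
*If $p>r$, then $P$ can be taken classical.*

Taking $k=1$ gives quasipolynomial bounds for every norm $U^{r+1}(\mathbb F_p^n)$. The case $p>r$ of Theorem 1 follows fairly directly from the structure theorem of [2], which we use as an input. The main new content is the case $p\le r$. We do not obtain polynomial bounds.

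Tidor [9, Conjecture 6.1] conjectured that approximately symmetric multilinear forms are close to symmetric ones, with polynomial bounds. He proved this for three variables. Over $\mathbb F_2$, Milićević disproved it for four variables [4] and proved it with weaker bounds for five [3]. We settle all cases.

**Theorem 2.** *Suppose that $p$ is odd or $d$ is odd, and let $K\ge2$. Let $T$ be a $d$-linear form over $\mathbb F_p$ such that $\sigma T-T$ has partition rank at most $K$ for every permutation $\sigma$ of the variables. Then $T$ is within partition rank $K^{O_{p,d}(1)}$ of a symmetric form. If $p=2$ and $d\ge4$ is even, there is no bound depending only on $K$ and $d$.*

### Method

By [2], the derivatives of $f$ correlate with a multilinear form, and the problem is to integrate that form. Sections 3 and 4 symmetrize it by a calculation in the first cohomology of symmetric groups. This leaves one obstruction, in characteristic 2. Sections 5–7 pass from symmetric forms to derivatives of polynomials. Section 8 shows that the obstruction vanishes for forms that come from functions.

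Several ideas are borrowed. The weak regularization in Lemma 3.1 is in the spirit of [5, 8]. Tao and Ziegler [10] used divided powers to decompose symmetric forms. Example 4.4 generalizes [4]. Substitutions like that in Step 4 of Section 7 occur in [3, 9]. Replacing a function by its dual function is the device used in Peluse's degree lowering, which Manners calls stashing.

## 2. Conventions and quoted results

A *form* is a multilinear map to $\mathbb F_p$, and its *order* is its number of variables. Its *partition rank* is the least number of products $A(h_I)B(h_{I^c})$ of forms, with $I,I^c\neq\emptyset$, that sum to it. A nonzero linear form has infinite partition rank. Put $\operatorname{bias}T=\mathbb E\,\omega^T$. In a list of arguments, $x^p$ means $p$ copies of $x$.

We regard $p$ and all orders as constants, and fix a parameter $K\ge2$.

* *Few* means at most $K^{O(1)}$. *Small codimension* means codimension at most $K^{O(1)}$.
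* *Large* and *dense* mean of size, or of density, at least $\exp(-K^{O(1)})$. Two functions *correlate* if their inner product is large in modulus.
* $T\approx T'$, or "$T$ is close to $T'$", means that $T-T'$ has partition rank at most $K^{O(1)}$.
* $T$ is *almost symmetric* if $\sigma T\approx T$ for all $\sigma$ in the symmetric group $\mathfrak S_d$.

In each statement, the exponents in the conclusion depend only on those in the hypotheses, on $p$ and on the orders. Such statements are composed only a bounded number of times.

We use the following results.

**(Q1)** (Gowers–Cauchy–Schwarz.) If $b_i(y)$ is bounded and independent of $y_i$, then $|\mathbb E_yF(y)\prod_{i\le d} b_i(y)|$ is at most the box norm $\|F\|_\square$. Also $\|\omega^T\|_\square^{2^d}=\operatorname{bias}T$.

**(Q2)** (Janzer [6], Milićević [5].) If $\operatorname{bias}T$ is large, then $T\approx0$.

**(Q3)** (Warning [17].) If polynomials over $\mathbb F_p$ with degrees summing to $D$ have a common zero, then their common zeros have density at least $p^{-D}$.

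**(Q4)** (Sanders [14], with the Balog–Szemerédi–Gowers theorem.) If $A$ is dense in a vector space, then $2A-2A$ contains a subspace of small codimension. A partial map between vector spaces that respects a dense set of additive quadruples agrees with an affine map on a dense set.

**(Q5)** (Milićević [2, Theorem 4], for every $p$.) Let $V_1,\dots,V_m,W$ be vector spaces and let $A\subseteq V_1\times\dots\times V_m$ be dense. Suppose that $\phi:A\to W$ respects all additive quadruples in each variable when the others are fixed. Then $\phi$ agrees with a multiaffine map on a dense set.

**(Q6)** ([13].) A bounded function on $\mathbb F_2^n$ with large $U^3$ norm correlates with $\mathrm e(P)$ for some $P$ of degree at most 2.

**Lemma 2.1.**

(a) *Suppose that a form $T$ vanishes on the common zero set $Z$ of few forms, each in a nonempty proper subset of its variables. Then $T\approx0$.*

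(b) *If $T(y_1,\dots,y_p,z)$ is symmetric in the $y_i$, then $T(y^p,z)$ is a form. If moreover $T\approx0$ and the tuple $z$ is nonempty, then $T(y^p,z)\approx0$.*

*Proof.* (a) By (Q3), $\mathbb E\,1_Z\omega^T=\mathbb E\,1_Z$ is large. Apply (Q1) and (Q2).

(b) Linearity in $y$ follows from the binomial theorem. In each product in a decomposition of $T$, take the factor not involving the last variable of $z$. After setting every $y_i=y$, these factors vanish simultaneously on a dense set, by (Q3). There $T(y^p,z)$ vanishes identically in the last variable, so its bias is large. ∎

## 3. Configurations

Fix a space $V$ and an integer $e\ge2$, called the *level*. A *system* is a pair $\Sigma=(M,\mathcal N)$. Here $M$ is an $\mathfrak S_e$-invariant space spanned by few forms of order $e$ on $V$, and $\mathcal N$ is a set of few forms of orders between $1$ and $e-1$.

A *configuration* of $\Sigma$ is a tuple of vectors with some disjoint subtuples of length $e$ designated as *blocks*. We require every form in $M\cup\mathcal N$ to vanish on every subtuple, in every order, except possibly on the blocks. Subtuples use distinct positions. A configuration without blocks is *null*. A block $u$ has a *functional* $\lambda_u\in M^*$, given by $\lambda_u(B)=B(u)$.

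Enlarging a system only removes configurations, so we may always pass to a common enlargement of few systems.

For a list $w$ of few vectors, define $\Sigma[w]$ as follows. Take the forms in $\mathcal N$ and in a basis of $M$, substitute vectors from $w$ for some but not all variables in every possible way, and add the results to $\mathcal N$. If $w$ is a configuration of $\Sigma$, then so is its union with any configuration of $\Sigma[w]$.

**Lemma 3.1.** *Let $\Sigma$ be a system and let $L\le K^{O(1)}$. There is an $\mathfrak S_e$-invariant subspace $M_0\le M$, consisting of forms close to $0$, such that any list of $L$ functionals on $\bar M=M/M_0$ is the list of functionals of the blocks of some configuration.*

*Proof.* Call $u\in V^e$ *free over* a list $w$ if every form in $M\cup\mathcal N$ vanishes whenever between $1$ and $e-1$ of its arguments form a subtuple of $u$ and the rest come from $w$. Let $M(w)\le M$ consist of the forms vanishing on all such $u$. It is invariant and increases with $w$.

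It can increase strictly at most $\dim M$ times. So there is $w$ of length at most $eL(\dim M)^2$ such that appending at most $eL\dim M$ vectors never changes $M(w)$. Put $M_0=M(w)$. Its elements are close to $0$ by Lemma 2.1(a).

We can now choose $L$ batches of $\dim\bar M$ tuples, each tuple free over $w$ and all earlier tuples, so that the functionals in each batch are a basis of $\bar M^*$. These tuples are the blocks of a configuration: for a subtuple that is not a block, consider the last block it meets.

From a batch $(u^j)$ and scalars $c_j$, form the tuple
$$\Big(\sum_jc_ju^j_1,\ \sum_ju_2^j,\ \dots,\ \sum_ju_e^j\Big).$$
By multilinearity it has functional $\sum_j c_j\lambda_{u^j}$, and the $L$ tuples so obtained are the blocks of a configuration. ∎

To *prepare* $\Sigma$ means to make the following choices. Choose $M_0$, a basis $(B_i)$ of $\bar M$ with dual basis $(\lambda_i)$, and a configuration $w$ of *reference blocks*, containing a sufficiently large constant number of blocks with each functional $\lambda_i$. Let $\Sigma'$ be $\Sigma[w]$ together with the factors in short partition-rank decompositions of a basis of $M_0$. Then:

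* A form in $M$ that vanishes on all blocks of $\Sigma$ lies in $M_0$.
* Blocks of $\Sigma'$ have functionals in $\bar M^*$.
* Adjoining reference blocks to a configuration of $\Sigma'$ gives a configuration of $\Sigma$.

### Depth and symbols

Let $a\ge1$. A form has *depth $a$* if, for some system, it vanishes on all configurations with fewer than $a$ blocks. Among the forms of a given order $m$, let $F^a(\Sigma)$ be the span of the multiples of forms in $\mathcal N$ and of the products
$$A_1(h_{I_1})\cdots A_a(h_{I_a})\,C(h_{\rm rest}),\qquad A_j\in M.$$
Here the $I_j$ are disjoint, and the *cofactor* $C$ is arbitrary, possibly a scalar. Elements of $F^a(\Sigma)$ have depth $a$.

Suppose $m\ge ae$, and prepare $\Sigma$. Let $Z$ be the set of null configurations of $\Sigma'$ of length $m-ae$, and let $N$ be the space of restrictions of forms to $Z$.

Let $c\in F^a(\Sigma)$. Consider a configuration $(u^1,\dots,u^a,z)$ of $\Sigma$ with $z\in Z$ and with blocks $u^j$ whose functionals lie in $\bar M^*$. Only the terms of $c$ whose $M$-factors sit on the blocks survive. Hence
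$$c(u^1,\dots,u^a,z)=\kappa(c)(\lambda_{u^1},\dots,\lambda_{u^a},z)\tag{1}$$
for a tensor $\kappa(c)\in E:=\bar M^{\otimes a}\otimes N$, the *symbol* of $c$. Evaluation on reference blocks shows that it is unique.

The map $\kappa$ is equivariant under $\Pi=(\mathfrak S_e\wr\mathfrak S_a)\times\mathfrak S_{m-ae}$. Using all placements of the blocks gives an $\mathfrak S_m$-equivariant surjection
$$\hat\kappa:F^a(\Sigma)\longrightarrow\operatorname{Ind}_\Pi^{\mathfrak S_m}E.$$
Forms in its kernel have depth $a+1$, as witnessed by $\Sigma'$.

**Lemma 3.2.** *A form $c$ of depth $a$ lies in $F^a(\Sigma)$ for some system $\Sigma$.*

*Proof.* We induct on the order $m$, for all levels at once. The case $m=0$ is trivial.

We first show that if $c\in F^b(\Sigma)$ has depth $b+1$, then $c$ lies in $F^{b+1}$ of a larger system. We may assume that $\Sigma$ witnesses the depth. Prepare $\Sigma$, and expand $c$ using lifts of the $B_i$ and a basis of $M_0$. After collecting terms there are few cofactors. Terms with a factor in $M_0$ are sums of multiples of lower-order forms of $\Sigma'$. The cofactors of the other products vanish on $Z$, by evaluation on reference blocks. By induction they lie in $F^1$ of a larger system. This proves the assertion.

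It remains to treat $a=1$. If $m\le e$, add $c$ to the system. If $m>e$, Lemma 2.1(a) gives $c\approx0$, so $c\in F^1$ at level $m-1$.

Suppose that $c\in F^1$ at a level $e'>e$. At that level $c$ has every depth, since the whole given level-$e$ system can be put into $\mathcal N$. The assertion above then gives $c\in F^m$ at level $e'$. Thus $c$ is a sum of multiples of few forms of order less than $e'$, so $c\in F^1$ at level $e'-1$. Descend to level $e$. ∎

Say that a form has *depth 1 at level 1* if it vanishes when all its arguments lie in some subspace of small codimension. We will use the following consequence of Lemma 3.2.

**Descent.** *A form of order $m\ge2$ that is close to $0$ has depth 1 at level $\lfloor m/2\rfloor$. A form of order $m$ with depth greater than $m/e$ at level $e$ has depth 1 at level $e-1$.*

### Products

Let $y_j$ and $C$ be forms, and let $\alpha$ be a multiset of indices with multiplicities $\alpha_j$. Define $\gamma_\alpha(y)C$ as follows. For each $j$, choose an unordered family of $\alpha_j$ sets of variables of size equal to the order of $y_j$, with all chosen sets disjoint. Evaluate $y_j$ on each of its sets and $C$ on the remaining variables, always in increasing order. Multiply these values, and sum over all choices. If all the factors are symmetric, so is the product.

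We will also use this fact from linear algebra.

**(L)** Let $\Theta_z\in\bar M^{\otimes b}$ be symmetric tensors indexed by $z$. Among the contractions $\Theta_z(\cdot,\lambda_{i_2},\dots,\lambda_{i_b})$, choose a basis $(B_j')$ of their span. Then
$$\Theta_z=\sum_{j_1,\dots,j_b}C_{\{j_1,\dots,j_b\}}(z)\,B'_{j_1}\otimes\dots\otimes B'_{j_b}.$$
Each coefficient depends only on the multiset of indices, and is a fixed linear combination of the coordinates $\Theta_z(\lambda_{i_1},\dots,\lambda_{i_b})$.

## 4. Almost symmetric forms

Let $T$ have order $d$, and fix a level $2\le e\le d/2$. Call $T$ *$a$-symmetric* if every $\sigma T-T$ has depth $a$. Equivalently, for some system, its value on a configuration with fewer than $a$ blocks is independent of the order of the entries.

For $p=2$, a *tetrad* consists of four blocks $v^0,\dots,v^3$ of a configuration with the same functional. Regarding blocks as pure tensors, we represent the tetrad by
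$$\eta=\sum_{1\le i\ne j\le3}v^i\otimes v^j\in V^{\otimes2e},$$
and write $\lambda_\eta$ for the common functional. Then
$$\eta=(v^0+v^1)\otimes(v^2+v^3)+(v^0+v^2)\otimes(v^1+v^3)+(v^0+v^3)\otimes(v^1+v^2).$$
The tensor $v^0+v^1$ is the sum of $\bigotimes_l(v^0_l+v^1_l)$ and the $2^e-2$ mixed pure tensors. All of these are null, and likewise for the other pairs. Therefore:

**(T)** *Inside any configuration, $\eta$ expands as a sum of tuples that contribute no blocks.*

**Lemma 4.1.** *Let $T$ be $a$-symmetric, where $1\le a\le d/e$.*

(i) *If $p$ is odd or $a=1$, then $T$ is close to an $(a+1)$-symmetric form.*

(ii) *If $p=2$ and $a\ge2$, then there is a system on whose configurations*
$$T(\eta,u^3,\dots,u^a,z)=\sum_{i,i_3,\dots,i_a}\lambda_\eta(B_i)\,B_{i_3}(u^3)\cdots B_{i_a}(u^a)\,C_{i,i_3,\dots,i_a}(z).\tag{2}$$
*Here $\eta$ is a tetrad, the $u^j$ are blocks, $z$ is null, the $C$'s are forms, and the $B_i$ are few elements of $M$ that are symmetric on every block.*

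(iii) *If, in case (ii), the left side of (2) vanishes identically for some system, then the conclusion of (i) holds.*

*Proof.* Choose and prepare a system $\Sigma$ with $c_\sigma:=\sigma T-T\in F^a(\Sigma)$ for all $\sigma$. For (iii), include the system in the hypothesis.

Suppose that the cocycle $\hat\kappa(c_\sigma)$ is the coboundary of $\hat\kappa(U)$, with $U\in F^a(\Sigma)$. Then $U\approx0$ and $T-U$ is $(a+1)$-symmetric. By Shapiro's lemma, it is therefore enough to study the class of $\kappa(c_\sigma)$ in $H^1(\Pi,E)$. We first make it vanish on $\Pi_0=\mathfrak S_e^a\times\mathfrak S_{d-ae}$.

On $\mathfrak S_{d-ae}$ it vanishes for any prepared system. Indeed, there it is the coboundary of the element of $E$ whose coordinates are the functions $T(u^1,\dots,u^a,\cdot)|_Z$, with the $u^j$ reference blocks.

Now consider the first factor $\mathfrak S_e$. For $w=(u^2,\dots,u^a,z)$, with reference blocks $u^j$ and $z\in Z$, the formula
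$$m^w_\sigma=\kappa(c_\sigma)(\cdot,\lambda_{u^2},\dots,\lambda_{u^a},z)$$
defines a cocycle $\mathfrak S_e\to\bar M$. These cocycles span a space of dimension at most $e!\dim M$. Choose few $w$ whose cocycles span it.

Enlarge the system to contain $\Sigma'[z]$ and the form $A_w=T(\cdot,w)$ for every chosen $w$, and prepare it again. By (1), the new symbols are the images of the old ones. Also by (1), a lift of $m^w_\sigma$ agrees with $\sigma A_w-A_w$ on every block of the enlarged system. So the two are equal in the new $\bar M$. The class now vanishes on the first factor $\mathfrak S_e$, and by conjugacy on each of them. By the Künneth formula it vanishes on $\Pi_0$.

By inflation–restriction, the class is represented by a cocycle
$$\theta:\mathfrak S_a\longrightarrow(\bar M^{\mathfrak S_e})^{\otimes a}\otimes N^{\mathfrak S_{d-ae}}.$$
Choose the basis of $\bar M$ to contain a basis of $\bar M^{\mathfrak S_e}$. The target is a permutation module for $\mathfrak S_a$ whose point stabilizers $Y$ are products of symmetric groups. Its first cohomology is a direct sum of groups $\operatorname{Hom}(Y,\mathbb F_p)$. These vanish if $p$ is odd or $a=1$, proving (i).

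Let $p=2$, and let $\tau$ exchange the first two blocks. Each $Y$ is generated by transpositions. So the class vanishes if all the coefficients $\theta_\tau(\lambda_i,\lambda_i,\lambda_{i_3},\dots,\lambda_{i_a},z)$ vanish.

The value of a coboundary at $\tau$ vanishes when the first two functionals are equal. Hence, on the configurations allowed in (1),
$$T(\eta,u^3,\dots,u^a,z)=\sum_{1\le i<j\le3}c_\tau(v^i,v^j,u^3,\dots,u^a,z)=\theta_\tau(\lambda_\eta,\lambda_\eta,\lambda_{u^3},\dots,\lambda_{u^a},z).$$
Taking reference blocks proves (iii). Since $\tau^2=1$, the tensor $\theta_\tau$ is symmetric in its first two places. The last expression is therefore linear in $\lambda_\eta$. This proves (ii), for the system $\Sigma'$ of the second preparation. ∎

**Lemma 4.2.** *Let $p=2$ and $d>2e$. For $2\le a\le d/e$, every $a$-symmetric form $T$ is close to an $(a+1)$-symmetric form.*

*Proof.* **Case $a\ge3$.** Prepare a system witnessing $a$-symmetry and (2). We use only blocks with functionals in $\bar M^*$, so we may assume that the $B_i$ in (2) lift part of the basis of $\bar M$.

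For a multiset $\alpha=\{i_3,\dots,i_a\}$ of their indices, obtain $T_\alpha$ from $T$ by inserting distinct reference blocks with functionals $\lambda_{i_3},\dots,\lambda_{i_a}$. Each $T_\alpha$ is 2-symmetric. Hence
$$U=\sum_{|\alpha|=a-2}\gamma_\alpha(B)\,T_\alpha$$
is $a$-symmetric, and clearly $U\approx0$. By (T) and (2), on configurations of $\Sigma'$,
$$U(\eta,u^3,\dots,u^a,z)=\sum_{i_3,\dots,i_a}B_{i_3}(u^3)\cdots B_{i_a}(u^a)\,T_{\{i_3,\dots,i_a\}}(\eta,z)=T(\eta,u^3,\dots,u^a,z).$$
Apply Lemma 4.1(iii) to $T-U$.

**Case $a=2$.** Say that $T$ has *height at most $b$* if, for some system, $T(\eta_1,\dots,\eta_{b+1},z)=0$ on all configurations consisting of $b+1$ tetrads and a null tuple $z$. This holds vacuously for $b=\lfloor d/2e\rfloor$. For $b\ge1$, we lower the height by subtracting a 2-symmetric form close to $0$. At height 0, Lemma 4.1(iii) finishes the proof.

Prepare a system witnessing the height, 2-symmetry and (2). By (T), $T(\eta_1,\dots,\eta_b,z)$ is symmetric in the tetrads. By (T) and (2), it is a linear function of $\lambda_{\eta_1}$ when the other entries are fixed. Replacing the tetrads one at a time by reference tetrads gives
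$$T(\eta_1,\dots,\eta_b,z)=\Theta_z(\lambda_{\eta_1},\dots,\lambda_{\eta_b})$$
with symmetric tensors $\Theta_z\in\bar M^{\otimes b}$. This holds on configurations of $\Sigma'$, with reference tetrads also allowed.

Apply (L). Each $B_j'$ corresponds to a form $y_j=T(\cdot,\eta_2,\dots,\eta_b,z_j)$ of order $2e$, where the $\eta_l$ are reference tetrads. Each $C_\alpha$ is the restriction of a linear combination of forms $T(\eta_1,\dots,\eta_b,\cdot)$, again with reference tetrads. Denote that combination by $C_\alpha$ too.

Pass to a system containing every $\Sigma'[z_j]$. For this system, the $y_j$ and $C_\alpha$ are 2-symmetric by (T). Moreover $y_j(\eta)=\lambda_\eta(B'_j)$, and $C_\alpha(\eta,z)=0$ by the height assumption. Put
$$U=\sum_{|\alpha|=b}\gamma_\alpha(y)\,C_\alpha.$$
This form is 2-symmetric, and $U\approx0$ because $2e<d$.

Let $Q=\gamma_\alpha(y)C$, where $C$ is 2-symmetric and $C(\eta,z)$ always vanishes. Consider $Q(v,v',z)+Q(v',v,z)$ for blocks $v,v'$ and null $z$. Match the terms in which each factor receives the same entries. By 2-symmetry, matched terms cancel unless one factor receives both blocks. Thus
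$$Q(\eta,z)=\sum_{j:\,\alpha_j>0}y_j(\eta)\,\big(\gamma_{\alpha-\{j\}}(y)C\big)(z).$$
By (T) we can iterate this formula. It gives $U(\eta_1,\dots,\eta_b,z)=\Theta_z(\lambda_{\eta_1},\dots,\lambda_{\eta_b})$, so $T-U$ has height at most $b-1$. ∎

**Proposition 4.3.** *Let $T$ be almost symmetric of order $d$. Unless $p=2$ and $d\ge4$ is even, $T$ is close to a symmetric form.*

*If $p=2$ and $d=2e\ge4$, there is an almost symmetric form $\operatorname{ob}(T)$ of order $e$, defined up to $\approx$, with these properties.*

(a) *$\operatorname{ob}$ is additive and commutes with pullback by linear maps.*

(b) *$\operatorname{ob}(T)\approx0$ if and only if $T$ is close to a symmetric form.*

(c) *Let $W=V_1\times\dots\times V_e$ with $V_j\le V$, and let $\beta$ be a form on $W$. Suppose that, for all $x,y\in W$,*
$$T(x,y)+T(y,x)=\sum_{I\subseteq[e],\ e\in I}\beta(x_I,y_{I^c})\,\beta(y_I,x_{I^c}).$$
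*Then $\operatorname{ob}(T)|_W\approx\beta$. In particular, $\operatorname{ob}(T)|_W\approx0$ if $T$ vanishes on $W\times W$.*

*Proof.* The case $d=1$ is trivial. Otherwise start at level $\lfloor d/2\rfloor$, and apply Lemmas 4.1 and 4.2 and Descent. In a bounded number of steps we reach a form close to $T$ that is symmetric on a subspace of small codimension. Composing it with a projection onto that subspace gives a symmetric form close to $T$.

The only step that can fail is $p=2$, $d=2e$, $a=2$, at the first level. There Lemma 4.1(ii) gives a form $B$ with
$$T(\eta)=\lambda_\eta(B)\quad\text{for all tetrads of some system}.\tag{3}$$
Forms close to $0$ vanish on the tetrads of some system, by (T). So (3) also holds for the original $T$.

By Lemma 3.1, a form of order $e$ is close to $0$ exactly when, for some system containing it, every $\lambda_\eta$ kills it. Hence (3) defines $\operatorname{ob}(T)=B$ up to $\approx$, and (a) follows. Permuting the entries of all four blocks in the same way leaves $T(\eta)$ unchanged, by (T), so $B$ is almost symmetric. Symmetric forms vanish on tetrads, which together with Lemma 4.1(iii) gives (b).

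For (c), choose projections $\pi_j:V\to V_j$ and use them to extend $\beta$ to $V^e$. Take a system containing $\beta$ and witnessing (3). Enlarge it by all precompositions of its forms with tuples of the $\pi_j$. Applying $\pi=(\pi_1,\dots,\pi_e)$ to the blocks of a tetrad of the enlarged system gives a tetrad of the original system. In the hypothesis only $I=[e]$ then contributes, so
$$B(\pi v^0)=T(\pi\eta)=3\beta(\pi v^0)^2=\beta(\pi v^0).$$
Thus $(B-\beta)\circ\pi\approx0$. ∎

**Example 4.4.** Let $p=2$, $s\ge1$ and $X=X_1\oplus\dots\oplus X_s$. Let $\beta$ be a form on $X_1\times\dots\times X_s\times Y$. In coordinates on $Y$, write $\beta(x_1,\dots,x_s,u)=\sum_ib_i(x)u_i$. For $x\in X$, define a bilinear form on $Y$ by
$$A_0(x)(u,v)=\sum_{i<j}b_i(x)b_j(x)u_iv_j.$$
Then
$$A_0+A_0^{\mathsf T}=b\otimes b+\operatorname{diag}(b).\tag{4}$$

Define a form $T_\beta$ of order $2s+2$ on $X\oplus Y$ by specifying it on arguments lying in $X$ or $Y$. If exactly two arguments $u,v$ lie in $Y$, in that order, and the others form $h\in X^{2s}$, its value is $\Delta_hA_0(u,v)$. Otherwise its value is zero.

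By (4), exchanging $u$ and $v$ changes the value by
$$\sum_{|I|=s}(\Delta_{h_I}b\cdot u)(\Delta_{h_{I^c}}b\cdot v).$$
So every $\sigma T_\beta-T_\beta$ has partition rank $O_s(1)$. Proposition 4.3(c) gives
$$\operatorname{ob}(T_\beta)\approx\beta\quad\text{on }X_1\times\dots\times X_s\times Y.\tag{5}$$

*Proof of Theorem 2.* The positive part is in Proposition 4.3. For the negative part, suppose that $T_\beta$ is within partition rank $K$ of a symmetric form. By (5) and Proposition 4.3(b), $\beta$ has partition rank at most $K^{O(1)}$. But $\beta$ is arbitrary. ∎

## 5. Diagonals and integrable forms

For a symmetric form $S$ of order at least $p$, put $DS(x,z)=S(x^p,z)$. Call a symmetric form *classical along* a subspace $X$ if $DS(x,\cdot)=0$ for $x\in X$, and *classical* if this holds for all $x$. Symmetric forms of order less than $p$ count as classical.

**Lemma 5.1.** *Suppose that the factors of $\gamma_\alpha(y)C$ are symmetric and every $y_j$ has order at least 2. If the arguments include some disjoint groups of $p$ equal vectors, then the terms that split a group between factors sum to zero.*

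*Proof.* Cycling each group gives an action of a $p$-group on the terms that preserves their values. So only fixed terms matter. In a fixed term, consider a set of variables that is assigned to a factor and meets a group. If the corresponding cycle fixes this set, the set contains the group. Otherwise its $p$ translates are disjoint and are assigned to the same $y_j$. They must then be singletons, which is impossible. ∎

In particular, such a product is classical along $X$ if its factors are.

**Lemma 5.2.** *Let $A\approx0$ be symmetric and classical along $X$, of order $m\ge2$. Then $A$ is a sum of few products $\gamma_\alpha(y)C$ and a form vanishing on a subspace of small codimension. In each product, $\alpha$ is nonempty, the $y_j$ have orders between $2$ and $m/2$, and all factors are symmetric and classical along $X$.*

*Proof.* We use Descent. Suppose that the current remainder $A$ has depth $a$ at level $e$. Its symbol is a family of symmetric tensors $\Theta_z\in\bar M^{\otimes a}$. Apply (L).

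As before, this gives forms $y_j=A(\cdot,u^2,\dots,u^a,z_j)$, and forms $C_\alpha$ that are linear combinations of the $A(u^1,\dots,u^a,\cdot)$. Here all the $u^l$ are reference blocks. These forms are symmetric and classical along $X$.

Enlarge the system to contain every $\Sigma'[z_j]$ and every $y_j$. By (1), $A$ agrees with $\sum_{|\alpha|=a}\gamma_\alpha(y)C_\alpha$ on configurations with at most $a$ blocks. The difference has depth $a+1$, and is still symmetric and classical along $X$. ∎

**Proposition 5.3.** *Let $S$ be symmetric of order $d>p$ on $V$, and let $X\le V$. If $DS\approx0$ on $X\times V^{d-p}$, then $S$ is close to a symmetric form that is classical along $X$.*

*Proof.* For $x_i\in X$, put $S^{[m]}(x_1,\dots,x_m;z)=S(x_1^p,\dots,x_m^p,z)$, with $S^{[m]}=0$ if $pm>d$. Let $m\ge1$ be maximal with $S^{[m]}\ne0$. It suffices to lower $m$ by changing $S$ to a close symmetric form, because Lemma 2.1(b) shows that this preserves the hypothesis. The same lemma gives $S^{[m]}\approx0$.

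Let $X'$ be a new copy of $X$. A symmetric form on $X'\oplus V$ has *weight $j$* if it is supported on the products of summands with exactly $j$ copies of $X'$. Regard $S^{[m]}$ as such a form, of weight $m$ and order at least 2. It is classical along $X\le V$ because $S^{[m+1]}=0$.

Apply Lemma 5.2, split every factor into its weight components, and keep the products of total weight $m$. This uses the identity $\gamma_j(y+y')=\sum_i\gamma_i(y)\gamma_{j-i}(y')$. We obtain few products whose sum agrees with $S^{[m]}$ when all arguments lie in subspaces of small codimension.

Each factor $A$ of weight $j$ has a symmetric lift $\tilde A$ on $V$ with $\tilde A^{[j]}=A$ and $\tilde A^{[j+1]}=0$. To define it, extend a basis of $X$ to $V$. Given a tuple of basis vectors, extract as many groups of $p$ equal vectors from $X$ as possible. If there are exactly $j$ groups, replace each by the corresponding vector of $X'$ and evaluate $A$. Otherwise use the value zero. The required identities hold because $A$ is classical along $X$.

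For each of our products $Q$, let $\tilde Q$ be the corresponding product of lifts. It is close to $0$. By Lemma 5.1, $\tilde Q^{[m]}=Q$ and $\tilde Q^{[m+1]}=0$, since a factor of weight $j$ can receive at most $j$ groups.

Subtract all the $\tilde Q$ from $S$. Then compose with a projection that preserves $X$ and maps onto a suitable subspace of small codimension. The resulting form is close to $S$ and has $S^{[m]}=0$. ∎

Call a form of order $d$ *integrable* if it is a linear combination of powers $\ell^{\otimes d}$ of linear forms.

**Lemma 5.4.**

(a) *If $S$ is integrable of order $d$, there is a polynomial $P$ of degree at most $d$ with $\Delta_hP=S(h)/p$.*

(b) *For $d\ge p$, every integrable form of order $d-p+1$ equals $DS$ for some integrable $S$ of order $d$.*

(c) *Classical forms are integrable, and for them $P$ can be taken classical. All symmetric forms of order at most $p$ are integrable.*

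*Proof.* (a) On $\mathbb F_p$ there is a polynomial of every exact degree $d\ge1$ [10, Lemma 1.7]. Its $d$th difference is multiadditive, so it is a nonzero multiple of $h_1\cdots h_d/p$. Compose with linear forms and add.

(b) We have $D\ell^{\otimes d}=\ell^{\otimes(d-p+1)}$.

(c) Symmetric forms are functionals on the homogeneous polynomials of degree $d$ on $V^*$, and $\ell^{\otimes d}$ is evaluation at $\ell$. If such a polynomial vanishes on $V^*$, reduction by $t^p=t$ shows that each of its monomials has an exponent at least $p$. A classical form kills these monomials, so it lies in the span of the evaluations.

For a basis $(\epsilon_i)$ and a symmetric form $S$, put
$$P_S(x)=\sum_{|\alpha|=d}S(\epsilon^\alpha)\prod_i\binom{x_i}{\alpha_i}\in\mathbb F_p\qquad(x\in\mathbb Z^n),\tag{6}$$
where the tuple $\epsilon^\alpha$ contains $\alpha_i$ copies of $\epsilon_i$. The $d$th differences of $P_S$ are $S$. If $S$ is classical, only terms with all $\alpha_i<p$ occur, so $P_S/p$ is a classical polynomial on $V$.

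Finally, if $d=p$, then $S-(DS)^{\otimes p}$ is classical. ∎

**Lemma 5.5.** *Let $p$ be odd and let $S$ be symmetric of order $d>p$. If $DS$ is almost symmetric, then $S$ is close to an integrable form.*

*Proof.* We induct on $d$. By Proposition 4.3, $DS\approx S_1$ with $S_1$ symmetric. If $S_1$ has order greater than $p$, Lemma 2.1(b) gives $S_1(y^p,x,z)\approx S(x^p,y^p,z)$. The right side is symmetric in $x,y$, so $DS_1$ is almost symmetric.

By induction or Lemma 5.4(c), $S_1$ is close to an integrable form. Write that form as $D\tilde S$ with $\tilde S$ integrable. Now apply Proposition 5.3 and Lemma 5.4(c) to $S-\tilde S$. ∎

## 6. Forms realized by functions

In this section $G$ is any finite abelian group and $\mathbf H=(H_1,\dots,H_d)$ is a list of subgroups. A form on $\mathbf H$ means a form on the spaces $H_i/pH_i$. A bounded function $f$ *realizes* $T$ on $\mathbf H$ if
$$\mathbb E_{x,h}\,\partial_hf(x)\,\omega^{-T(h)}=\mathbb E_x\big\|f(x+y_1+\dots+y_d)\,\omega^{-T(y)}\big\|_\square^{2^d}\tag{7}$$
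is large. Realizing $0$ is the same as having large $U(\mathbf H)$ norm.

**Lemma 6.1.**

(a) *$f$ realizes $T$ if and only if $f(x+\sum y_i)\omega^{-T(y)}$ correlates with a product of bounded functions $b_i(x,y)$, with $b_i$ independent of $y_i$. In that case $f$ realizes every $T'\approx T$.*

(b) *Realization passes to subgroups $H_i'\le H_i$.*

(c) *If $f$ realizes $T$, there is a bounded dual function $f^*$ such that $f^*$, and every bounded function correlating with it, realizes $T$. If $f^*$ realizes $T'$ on subgroups $H'_i\le H_i$, then $T'\approx T$ there.*

*Proof.* (a) Expanding $\partial_hf$ gives one direction, and (Q1) gives the other. For the last assertion, Fourier expand $\omega^{T-T'}$ as a function of the few factors in a decomposition of $T-T'$, and keep one term.

(b) With $h'=(h_2,\dots,h_d)$, the quantity (7) equals
$$\mathbb E_{h',x}\big|\mathbb E_{y\in H_1}\partial_{h'}f(x+y)\,\omega^{-T(y,h')}\big|^2.$$
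By Cauchy–Schwarz, this does not decrease when $H_1$ shrinks. The same applies to each $H_i$.

(c) With $\mathcal C$ denoting conjugation, put
$$f^*(x)=\mathbb E_h\,\omega^{T(h)}\prod_{I\subsetneq[d]}\mathcal C^{d-|I|+1}f\Big(x-\sum_{i\notin I}h_i\Big).$$
By (a), every bounded function correlating with $f^*$ realizes $T$. Since $\mathbb Ef\overline{f^*}$ equals (7), $\|f^*\|_2$ is large, so this includes $f^*$ itself.

Substitute $h+y$ for $h$. This expresses $f^*(x+\sum y_i)$ as $\omega^{T(y)}$ times an average of products of bounded functions, each independent of some $y_i$. If $f^*$ realizes $T'$, then (a) and (Q1) show that $T-T'$ has large bias. ∎

If $G=\bigoplus G_i$, a *component* is a product $G_{i_1}\times\dots\times G_{i_d}$. It *fits* $\mathbf H$ if some reordering of it lies in $\prod H_j$.

**Corollary 6.2.** *Suppose that each $H_j$ is a sum of some of the $G_i$. Then every form realized on $\mathbf H$ extends to an almost symmetric form on $G^d$ that vanishes on the components that do not fit.*

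*Proof.* The function $f^*$ realizes the restriction of the form to each component. By Lemma 6.1(c), restrictions to components that differ by a reordering are close after that reordering. Define the extension on each remaining fitting component by choosing one reordering that lies in $\prod H_j$. ∎

Put $\psi(h)=\mathbb E_x\partial_hf(x)$, so that $\mathbb E|\psi|^2=\|f\|_{U(\mathbf H,G)}^{2^{d+1}}$. For $h'=(h_1,\dots,h_{d-1})$, let $\nu_{h'}$ be the Fourier transform of $\psi(h',\cdot)$ on $H_d$. Its values are nonnegative and sum to at most 1. So if $\mathbb E|\psi|^2$ is large, then $\nu_{h'}$ has a large value for a dense set of $h'$.

The next lemma is Gowers's argument from [15].

**Lemma 6.3.** *Let $d=2$. If $\nu_h(\phi(h))$ is large for all $h$ in a dense set $A\subseteq H_1$, then $\phi$ respects a dense set of additive quadruples.*

*Proof.* The quantity
$$\mathbb E_{y\in H_2}\ \mathbb E_{x,h}\,1_A(h)\overline{\phi(h)(y)}\ \partial_yf(x+h)\overline{\partial_yf(x)}$$
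is large. By (Q1), the inner average has modulus at most the $U^2(H_1)$ norm of $h\mapsto1_A(h)\phi(h)(y)$. The mean over $y$ of the fourth power of this norm is the density of respected quadruples. ∎

**Lemma 6.4.** *Suppose that $\mathbb E|\psi|^2$ is large and that $\psi(h)$ depends only on the classes of the $h_i$ modulo $pH_i$. Then $f$ realizes a form on $\mathbf H$.*

*Proof.* For a dense set of classes $h'$, choose $\phi(h')\in(H_d/pH_d)^*$ at which $\nu_{h'}$ is large. If $d=1$ we are done.

Otherwise take each coordinate of $h'$ in turn. On every line in that direction on which the domain is dense, apply Lemma 6.3 to the appropriate derivative of $f$. By (Q4), we can shrink the domain so that it stays dense and $\phi$ is affine on every line in that direction.

By (Q5), $\phi$ now agrees on a dense set with a multiaffine map $\Phi$. Since $\nu\ge0$, the average $\mathbb E_h\psi(h)\omega^{-\Phi(h')(h_d)}$ is large. By Lemma 6.1(a), $f$ realizes the multilinear part of $\Phi(h')(h_d)$. ∎

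**Lemma 6.5.** *Let $W\le E$ be finite abelian groups with $pE\subseteq W$. Suppose that $\Gamma\subseteq E$ meets each coset of $W$ at most once and contains at least $\delta|E/W|^3$ additive quadruples. Then $\gamma\mapsto p\gamma$ is constant on at least $(\delta/2)^{O_p(1)}|E/W|$ elements of $\Gamma$.*

*Proof.* The Balog–Szemerédi–Gowers theorem and Plünnecke's inequality [16] give $\Gamma'\subseteq\Gamma$ with $|\Gamma'|\ge|E/W|/L$ whose $(p+1)$-fold sumset has size at most $L|\Gamma'|$. Here $L=(2/\delta)^{O_p(1)}$. The set $R=\{p\gamma:\gamma\in\Gamma'\}$ lies in $W$, so $|\Gamma'||R|=|\Gamma'+R|\le L|\Gamma'|$. Thus $|R|\le L$. ∎

**Lemma 6.6.** *Let $q\ge p^2$ be a power of $p$, and let the $H_i$ be coordinate subgroups of $(\mathbb Z/q)^n$. Suppose that $\mathbb E|\psi|^2$ is large and that there are forms $R_i$ on $\mathbf H$ with*
$$\psi(h_1,\dots,h_i+pv,\dots,h_d)=\psi(h)\,\omega^{-R_i(h_1,\dots,v,\dots,h_d)}\qquad(v\in H_i).$$
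*Then $R_i\approx R_j$ for all $i,j$.*

*Proof.* Fix the variables other than $h_i,h_j$. For a dense set of choices, the mean of $|\psi|^2$ is still large. By (Q2), it is therefore enough to treat $d=2$.

Write $\widehat{H_2}$ additively, identifying a linear form $\ell$ with the character $\omega^\ell$. The hypothesis for $i=2$ gives $p\chi=-R_2(h,\cdot)$ whenever $\nu_h(\chi)\ne0$. The hypothesis for $i=1$ says that $(h,\chi)\mapsto\nu_h(\chi)$ is invariant under the subgroup
$$L=\{(pv,-R_1(v,\cdot)):v\in H_1\}.$$
Since $q\ge p^2$, this subgroup meets $0\times\widehat{H_2}$ trivially.

Choose $\phi$ as in Lemma 6.3, with an $L$-invariant graph. Apply Lemma 6.5 to the image of that graph in $E=(H_1\times\widehat{H_2})/L$, with $W=\widehat{H_2}$. In $E$ we have
$$p(h,\phi(h))=(0,(R_1-R_2)(h,\cdot)).$$
So the linear map $h\mapsto(R_1-R_2)(h,\cdot)$ is constant on a dense set. Its kernel is therefore dense. ∎

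## 7. Integrating realized forms

Let $G=G_1\oplus\dots\oplus G_k$ be a vector space. For $t\ge1$ and $r\ge0$, consider the list
$$\mathbf H=(G_1^t,G_2,\dots,G_k,G^r),\qquad\text{of length }d=t+k-1+r.$$
A component fits when the index 1 occurs at least $t$ times and every other index occurs at least once. The list has *type I* if $t=1$. It has *type II* if $p=2$ and $r<k-1$. Type II is needed only for Section 8.

**Theorem 7.1.** *If $\mathbf H$ has type I or II, then every form realized on $\mathbf H$ is close to the restriction of an integrable form. If $t=1$ and $r<p-1$, that form can be taken classical.*

*Proof.* We treat type II first and then type I, in each case by induction on $d$. Type I uses Proposition 8.1 below, whose proof uses only type II. Let $f$ realize $T$, and extend $T$ by Corollary 6.2.

**Step 1: symmetry.** We claim that $T$ is close to a symmetric form. By Proposition 4.3 we may assume that $p=2$ and $d=2e\ge4$. We must show that $\operatorname{ob}(T)\approx0$ on each $W=G_{i_1}\times\dots\times G_{i_e}$.

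If $W\times W$ does not fit, this is Proposition 4.3(c). In type II it never fits, since fitting would require $d\ge t+2(k-1)$.

In type I, suppose that it fits. The sum map $\pi$ from the external direct sum $G'=G_{i_1}\oplus\dots\oplus G_{i_e}$ to $G$ is then onto. By Lemma 6.1(b), $f\circ\pi$ realizes $\pi^*T$ on $(G_{i_1},\dots,G_{i_e},(G')^e)$. Propositions 8.1 and 4.3(a) give the claim.

Thus $f$ realizes a symmetric form $S\approx T$ on $\mathbf H$. We may set $S$ to zero on the components that do not fit.

If $t=1$ and $r<p-1$, no index occurs $p$ times in a fitting component, so $S$ is classical. If $d\le p$, then $S$ is integrable. Exclude these cases from now on.

**Step 2: comparing diagonals.** Suppose that $r\ge p-1$. Let $\mathbf H_j$ be $\mathbf H$ with $d-j$ copies of $G$ removed, and put $m=d-p+1$. We claim that
$$\text{the forms }R_i(h)=S\big(h_i^p,(h_l)_{l\ne i}\big),\ 1\le i\le m,\text{ are close to one another on }\mathbf H_m.\tag{8}$$

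Choose bases of the $G_i$ and a power $q>d$ of $p$. Lift $f$ to $\tilde G=(\mathbb Z/q)^n$, and use tildes for the corresponding coordinate subgroups. For symmetric forms of order at most $d$, formula (6) defines functions on $\tilde G$.

For $j=d,d-1,\dots,m+1$ we construct $P:\tilde G\to\mathbb F_p$, with $d$th differences $S$, such that $g=f\omega^{-P}$ has large $U(\tilde{\mathbf H}_j)$ norm. For $j=d$, take $P=P_S$.

Suppose this has been done for $j+1$, where $j\ge m$. Put $\psi(h)=\mathbb E_x\partial_hg(x)$ on $\tilde{\mathbf H}_j$. Then $\mathbb E|\psi|^2$ is large. The function $f$ is $p\tilde G$-invariant, and $\Delta_{pv}=\Delta_v^p$ on $\mathbb F_p$-valued functions. So replacing $h_i$ by $h_i+pv$ multiplies $\psi(h)$ by $\omega^{-\rho}$, where
$$\rho=\Delta_v^p\prod_{l\ne i}\Delta_{h_l}P.$$

If $j>m$, then $\rho=0$. Also $p$ is odd, since $m<j<d$. Lemma 6.4, Corollary 6.2 and Proposition 4.3 show that $g$ realizes a symmetric form $S'$ on $\tilde{\mathbf H}_j$. Add $P_{S'}$ to $P$ and continue.

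If $j=m$, then $\rho=R_i(h_1,\dots,v,\dots,h_m)$, and Lemma 6.6 gives (8).

**Step 3: odd $p$.** Here $t=1$ and $r\ge p-1$. The form $DS$ vanishes on components that omit an index, and all other components fit $\mathbf H_m$. By (8), $DS$ is almost symmetric. Lemma 5.5 finishes the proof.

**Step 4: $p=2$.** Obtain $\mathbf H^-$ from $\mathbf H$ by removing a copy of $G_1$ if $t\ge2$, and a copy of $G$ otherwise. The induction hypothesis applies to $\mathbf H^-$.

By Lemma 6.1(b), $f$ realizes $S$ on $(G_1,\mathbf H^-)$. So for a dense set of $w\in G_1$, the function $\partial_wf$ realizes $S(w,\cdot)$ on $\mathbf H^-$. By induction, linearity in $w$ and (Q4), there is a subspace $W\le G_1$ of small codimension such that $S(w,\cdot)$ is close to an integrable form on $\mathbf H^-$ for every $w\in W$.

Shrink the first two entries of $(G_1,\mathbf H^-)$ to $W$, and write their variables as $h$ and $h+w$. We have
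$$\partial_h\partial_{h+w}f=\partial_hF_w,\qquad F_w(x)=\overline{f(x)f(x+w)}.$$
Hence, for some $w\in W$, the function $F_w$ realizes $DS+S(w,\cdot)$ on $\mathbf H^-$ with its first entry shrunk to $W$. Since $d-1\ge2$, the indicator $1_W(y_1)$ can be absorbed into $b_2$ in Lemma 6.1(a). So $F_w$ realizes this form on $\mathbf H^-$ itself. By induction and the choice of $W$,
$$DS\approx S'\quad\text{on }\mathbf H^-\tag{9}$$
for some integrable $S'$.

We claim that $DS(x,z)\approx S'(x,z)$ on every component for which $(x,x,z)$ fits $\mathbf H$. If $x$ ranges over $G_1$, this follows from (9). Otherwise $r\ge1$, the component of $(x,z)$ fits $\mathbf H_{d-1}$, and we can write $z=(y,z')$ with $y$ ranging over $G_1$. Then (8) and the first case give
$$S(x,x,y,z')\approx S(y,y,x,z')\approx S'(x,y,z').$$

Choose an integrable $\tilde S$ with $D\tilde S=S'$. Let $S_0$ equal $S-\tilde S$ on fitting components and zero elsewhere. By the claim, $DS_0\approx0$. By Proposition 5.3, $S_0$ is close to a classical form. Since $S=\tilde S+S_0$ on $\mathbf H$, the proof is complete. ∎

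**Corollary 7.2.** *Suppose that $\mathbf H$ has type I or II, $f$ is bounded and $\|f\|_{U(\mathbf H)}$ is large. Then $f\,\mathrm e(-P)$ has large $U(G_1^t,G_2,\dots,G_k)$ norm for some polynomial $P$ of degree at most $d-1$. If $t=1$ and $r<p$, then $P$ can be taken classical.*

*Proof.* If $r\ge1$, Lemma 6.4 shows that $f$ realizes a form on the list with one copy of $G$ removed. That list has the same type, so by Theorem 7.1 we may take the form to be integrable. Dividing $f$ by the polynomial phase from Lemma 5.4 gives a function with large norm for the shorter list. Repeat $r$ times. If $t=1$ and $r<p$, every form used can be taken classical. ∎

## 8. The obstruction vanishes

**Proposition 8.1.** *Let $p=2$, $s\ge1$, $X=X_1\oplus\dots\oplus X_s$ and $G=X\oplus Y$. Let $T$ be an almost symmetric form of order $d=2s+2$ on $G$ that is realized on $(X_1,\dots,X_s,Y,G^{s+1})$. Then*
$$\beta:=\operatorname{ob}(T)|_{X_1\times\dots\times X_s\times Y}\approx0.$$

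*Proof.* We use Theorem 7.1 and Corollary 7.2 only for type II. Since $T$ is almost symmetric, the order of the entries in a list does not matter. Let $f$ realize $T$.

**Step 1: making the function quadratic on cosets of $Y$.** The list $\mathbf J=(Y^3,X_1,\dots,X_s,G^{s-1})$ has type II, and $f$ realizes $T$ on it. Subtract an integrable form from $T$ and divide $f$ by the corresponding phase. We may then assume that $T\approx0$ on $\mathbf J$. This does not change $\operatorname{ob}(T)$.

Let $f^*$ be the dual function for $T$ on $(Y^2,X_1,\dots,X_s,G^s)$. It realizes $T$, so it realizes $0$ on $\mathbf J$. By Corollary 7.2, $f^*\mathrm e(-P)$ has large $U(Y^3,X_1,\dots,X_s)$ norm for some $P$ of degree at most $d-1$.

Expand the derivatives along the $X_i$ as a product over the corners of a box in $X$, and fix one corner. This gives bounded functions $g_i$, with $g_i$ independent of the $X_i$-coordinate, such that $(f^*\mathrm e(-P)\prod g_i)(x,\cdot)$ has large $U^3(Y)$ norm for a dense set of $x\in X$.

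Apply (Q6) for these $x$, and choose constant terms so that the correlations are nonnegative for all $x$. We obtain a function $F(x,y)=\mathrm e(P_x(y))$, with every $P_x$ of degree at most 2, such that $f^*$ correlates with $F\,\mathrm e(P)\prod\overline{g_i}$.

This product realizes $T$ by Lemma 6.1(c). The $d$ derivatives kill $\mathrm e(P)$, and Lemma 6.1(a) removes the $g_i$. So $F$ realizes $T$ on $(Y^2,X_1,\dots,X_s,G^s)$. For $u,v\in Y$ we have
$$\partial_u\partial_vF(x,y)=(-1)^{A_1(x)(u,v)},$$
where $A_1(x)$ is a *symmetric* bilinear form on $Y$.

**Step 2: a statement to be proved by downward induction.** Take $b$, $A_0$ and $T_\beta$ from Example 4.4. For $s\le j\le2s$, put $\mathbf X_j=(X_1,\dots,X_s,X^{j-s})$. Let $(*)_j$ be the following assertion.

> There is a map $A$ from $X$ to the bilinear forms on $Y$, satisfying $A+A^{\mathsf T}=b\otimes b+\operatorname{diag}(b)$, such that the function $g_A(x,u,v)=(-1)^{A(x)(u,v)}$ on $X\oplus Y\oplus Y$ realizes a form $T_j$ on $(\mathbf X_j,Y,Y)$.

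Here the last two entries are the two separate copies of $Y$. Realization says that
$$\mathbb E_{x\in X,\ h\in\mathbf X_j}\operatorname{bias}\big(\Delta_hA(x)+T_j(h,\cdot,\cdot)\big)\quad\text{is large}.\tag{10}$$
By Step 1 and (4), $(*)_{2s}$ holds with $A=A_1+A_0$ and $T_{2s}=T+T_\beta$.

Under $(*)_j$, the matrix in (10) has rank at most $K^{O(1)}$ for a dense set of $(x,h)$. Add its transpose. Since $\Delta_h(b\otimes b)$ has rank at most $2^j$, (Q2) gives
$$T_j(h,u,v)+T_j(h,v,u)+\sum_i(\Delta_hb_i)\,u_iv_i\approx0.\tag{11}$$

For $j=s$, the left side of (11) is symmetric in $u,v$, and equals $\beta(h,u)$ when $v=u$. Lemma 2.1(b) then gives $\beta\approx0$. So it remains to prove that $(*)_j$ implies $(*)_{j-1}$ for $j>s$.

**Step 3: symmetrizing $T_j$.** For $j>s$ we have $\Delta_hb=0$. By (11) and Corollary 6.2, $T_j$ extends to an almost symmetric form on $G$, supported on the components that contain $Y$ exactly twice and every $X_i$ at least once. For $j=2s$, take this extension to equal $T+T_\beta$ on those components.

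A component $W\times W$ is of this kind only if $j=2s$ and $W$ is a reordering of $X_1\times\dots\times X_s\times Y$. In that case (5) and Proposition 4.3(a),(c) show that the obstruction on $W$ is close to $\beta+\beta=0$. By Proposition 4.3, we may therefore replace $T_j$ by a symmetric form $S$ supported on the same components.

**Step 4: making $S$ classical along $X$.** Consider a component of $(h_1,h_2,h',u,v)$ in the support of $S$, with $h_1,h_2\in X_i$. Restrict (10) to it by Lemma 6.1(b), and average over $v$. For a dense set of $(h',u)$, we can then fix the coordinates of $x$ outside $X_i$ so that the following holds. The map $\phi=\Delta_{h'}A(\cdot)(u,\cdot):X_i\to Y^*$ satisfies
$$\Delta_{h_1}\Delta_{h_2}\phi(x)=B(h_1,h_2):=S(h_1,h_2,h',u,\cdot)$$
for a dense set of $(x,h_1,h_2)\in X_i^3$.

Since $B$ is symmetric and bilinear, $X_i\times Y^*$ is an abelian group under
$$(x,\xi)+(x',\xi')=(x+x',\ \xi+\xi'+B(x,x')).$$
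Each of the triples above gives an additive quadruple in the graph of $\phi$. Also $2(x,\xi)=(0,B(x,x))$. By Lemma 6.5, the linear map $x\mapsto B(x,x)$ is constant on a dense set, so its kernel is dense.

It follows that $S(x,x,h',u,v)$ has large bias. Summing over components gives $DS\approx0$ on $X\times G^j$. By Proposition 5.3, we may take $S$ to be classical along $X$.

**Step 5: lowering the order.** Formula (6) now gives a polynomial map $Q$ from $X$ to the symmetric bilinear forms on $Y$, with $\Delta_hQ=S(h,\cdot,\cdot)$ for $h\in X^j$. Replacing $A$ by $A+Q$ preserves $A+A^{\mathsf T}$, and $g_A$ then realizes $0$ on $(\mathbf X_j,Y,Y)$.

After differentiating along both copies of $Y$, the function $g_A$ depends only on the $X$-coordinate. So one entry $X$ of the list can be replaced by the whole group $X\oplus Y\oplus Y$. Lemma 6.4 gives $(*)_{j-1}$. ∎

## 9. Conclusion

*Proof of Theorem 1.* Put $K=2+\log(1/c)$. Corollary 7.2 with $t=1$ gives a polynomial $P$ of degree at most $k+r-1$ such that $f\,\mathrm e(-P)$ has large $U(G_1,\dots,G_k)$ norm. If $p>r$, then $P$ is classical.

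This norm is the box norm on $G_1\times\dots\times G_k$. Expand it as an average over pairs of opposite corners $x,x'$, and fix a suitable $x'$. Every factor other than $(f\,\mathrm e(-P))(x)$ is independent of some $x_i$. Grouping these factors gives the functions $g_i$. ∎

**Remark.** For $k\ge2$, classical polynomials suffice only when $p>r$. This is the range in the abstract and the proofs of [1], although the theorem there is printed with $p\ge r$.

To see this, let $r\ge p$. Take a classical form $\mu$ of order $k+r-p$ whose restriction to $(G_1,\dots,G_k,G^{r-p})$ has arbitrarily high partition rank. By Lemma 5.4, choose an integrable $S$ with $DS=\mu$, and a corresponding polynomial $P$. Then $\mathrm e(P)$ has $U(G_1,\dots,G_k,G^r)$ norm 1.

Suppose that $\mathrm e(P)$ correlates with $\mathrm e(Q)\prod g_i$, where $Q$ is classical of degree at most $k+r-1$. By Lemma 6.1(a) and (Q2), $S$ is close on $(G_1,\dots,G_k,G^{r-1})$ to the top-order form of $Q$, which is classical. Lemma 2.1(b) then gives $\mu\approx0$ on $(G_1,\dots,G_k,G^{r-p})$, a contradiction.
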